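\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Int}{int}
\def\HH{\mathbb H}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\eps{\epsilon}

\title{Kleinian groups with few generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the convex core of a hyperbolic $3$-manifold whose fundamental group has $r$ generators can be swept out by boundaries of area at most $4\pi(r-1)$. It follows that McMullen's conjecture on embedded balls holds, that the rank of a closed congruence arithmetic $3$-manifold is comparable to its volume, and that closed hyperbolic $3$-manifold groups do not have fixed price.
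\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{Kleinian group} is a torsion-free discrete group $\Ga$ of orientation preserving isometries of $\HH^3$, and its \emph{rank} is the least number of elements that generate it. When the rank is finite, the tameness theorem \cite{Agol1,CG} describes the ends of $M=\HH^3/\Ga$. Much less is known about what the value of the rank says about the geometry of $M$, especially when $M$ is closed.

One bridge between generators and geometry is the critical exponent $\delta$. Liu and Wang showed, in every dimension, that a finitely generated group is convex cocompact if $\delta$ is small \cite{LW1}, and geometrically finite if $\delta<1$ \cite{LW2}. In dimension three there is a quantitative statement. By results of Sullivan \cite{Sul} and Canary \cite{Can1}, a geometrically finite group of infinite covolume with $\delta\geq1$ satisfies
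\[
\delta(2-\delta)\vol(C(\Ga))\leq C\cdot\rank(\Ga),
\]
where $C(\Ga)$ is the convex core, $C$ is universal, and $\delta(2-\delta)$ is the bottom of the spectrum of $M$. The reason is that the rank bounds the area of $\partial C(\Ga)$. A closed manifold has no such boundary, and the inequality is empty because $\delta=2$. The natural substitute uses the first positive eigenvalue $\lambda_1$.

\begin{ques}\label{q:gap}
Is $\min\{\lambda_1(M),1\}\vol(M)$ bounded by a universal multiple of $\rank(\Ga)$ for closed hyperbolic $3$-manifolds?
\end{ques}

A related question concerns the injectivity radius. McMullen conjectured that it has a positive answer, see \cite{BS2,Bow}.

\begin{ques}\label{q:ball}
Is the radius of an embedded ball contained in $C(\Ga)$ bounded in terms of $\rank(\Ga)$ alone?
\end{ques}

For closed manifolds, both statements are known when the rank is replaced by the Heegaard genus \cite{Lac,BCW}, because a Heegaard splitting gives a sweepout of controlled area. However, the rank can be smaller than the genus \cite{Li}. We show that a generating set already gives such a sweepout. Below, $\Per(E)$ is the perimeter of $E$, that is, the area of its measure theoretic boundary, and sets are considered up to measure zero.

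\begin{theorem}\label{thm:main}
Let $\Ga$ be a Kleinian group generated by $r\geq1$ elements. Then there is an increasing family $(E_s)_{s\in[0,1]}$ of subsets of $M=\HH^3/\Ga$, continuous in $L^1_{loc}$, such that $E_0=\emptyset$, $E_1\supset C(\Ga)$, and
\[
\Per(E_s)\leq 4\pi(r-1)\quad\text{for all } s.
\]
\end{theorem}

This answers both questions. We write $h(M)$ for the Cheeger constant.

\begin{corollary}\label{cor:ball}
If $\Ga$ has rank $r$ and $C(\Ga)$ contains an embedded ball of radius $R$, then $\cosh R\leq 2r-1$.
\end{corollary}

\begin{corollary}\label{cor:gap}
If $M$ has finite volume and $\Ga$ has rank $r$, then
\[
h(M)\vol(M)\leq 8\pi(r-1).
\]
If $M$ is closed, then $\min\{\lambda_1(M),1\}\vol(M)\leq112\pi(r-1)$. If moreover $\Ga$ is a congruence arithmetic group, then $r>\vol(M)/470$.
\end{corollary}

The rank of a lattice is at most a constant times its covolume \cite{Gel}, so the last bound has the right order.

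\begin{remark}
White \cite{Wh} bounded the length of the shortest closed geodesic of a closed manifold in terms of the rank. The closest earlier results are due to Biringer and Souto, and assume a lower bound on the injectivity radius. Under that assumption they proved that only finitely many closed manifolds have bounded rank and $\lambda_1$ bounded below \cite{BS1}, and they bounded the Heegaard genus and the radius of embedded balls \cite{BS2}. Their bounds depend on the injectivity radius, and are not shown to be linear in the rank. Bowditch \cite{Bow} bounded the radius in Question \ref{q:ball} in terms of the topological type of $M$.
\end{remark}

Linearity has a consequence in ergodic theory. A group has \emph{fixed price} if all its essentially free probability measure preserving actions have the same cost. Gaboriau \cite{Gab} asked whether every countable group has this property. Ab\'ert and Nikolov \cite{AN} related cost to the \emph{rank gradient} $\lim_n(\rank(\Ga_n)-1)/[\Ga:\Ga_n]$ of a chain of subgroups. They deduced that fixed price is incompatible with a linear comparison between rank and Heegaard genus. Their argument, combined with Corollary \ref{cor:gap}, gives the following.

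\begin{corollary}\label{cor:cost}
Every cocompact Kleinian group has two decreasing chains of finite index normal subgroups, each with trivial intersection, such that one has positive rank gradient and the other has rank gradient zero. In particular, the group does not have fixed price.
\end{corollary}

For non-Haken manifolds we also obtain the linear comparison itself. We do not know whether it holds for all Haken hyperbolic manifolds.

\begin{corollary}\label{cor:genus}
There is a universal constant $C$ such that the Heegaard genus of every closed non-Haken manifold $M=\HH^3/\Ga$ is at most $C\cdot\rank(\Ga)$.
\end{corollary}

Finally, the proof gives a criterion for convex cocompactness in which the hypothesis is on the number of generators rather than on the critical exponent.

\begin{theorem}\label{thm:cc}
If $M=\HH^3/\Ga$ is closed, then every subgroup of $\Ga$ generated by fewer than $1+h(M)\vol(M)/(8\pi)$ elements is convex cocompact and has infinite index.
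\end{theorem}

\subsection*{Outline of the proof of Theorem \ref{thm:main}}
We map the Cayley tree of the free group on the generators to $\HH^3$, and take convex hulls $C_t$ of growing subtrees. Their projections to $M$ exhaust the convex core. We try to keep them inside a set of perimeter at most $4\pi(r-1)$. If this is possible at time $t$, we enlarge the set slightly and then decrease its perimeter until it becomes a mean convex domain $U$. The main step takes place in the cover of $U$, rather than of $M$, determined by the $r$ generating loops. There the lift of $C_t$ is surrounded by a surface of total genus at most $r$. After adding some thin polytopes to hide the vertices of $C_t$, the complement of the lift is locally CAT$(-1)$. So the surface can be straightened without leaving the cover or entering the lift. This brings the perimeter back down to $4\pi(r-1)$, and allows us to increase $t$.

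The straightening step is a version of the shrinkwrapping of Calegari and Gabai \cite{CG}, in the ruled form due to Soma \cite{So}. Length minimizing graphs of generators were used by White \cite{Wh}. Making a sweepout nested by minimizing perimeter is an idea found in \cite{CL}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:geom} constructs the polytopes $C_t$ and proves the perimeter bound inside a mean convex domain. Section \ref{sec:proof} contains the continuity argument and the proofs of the statements above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Kleinian groups and $3$-manifolds}
The convex core is $C(\Ga)=\Hull(\Lambda(\Ga))/\Ga$, where $\Lambda(\Ga)$ is the limit set. The group is \emph{convex cocompact} if $C(\Ga)$ is compact. This includes the case where $M$ is closed.

\begin{theorem}\label{thm:tame}
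Let $U$ be a compact, connected, orientable, irreducible $3$-manifold with nonempty boundary such that $\pi_1(U)$ does not contain $\mathbb Z^2$. Then every connected cover of $\Int U$ with finitely generated fundamental group is homeomorphic to the interior of a compact manifold.
\end{theorem}

Indeed, $\Int U$ has a complete hyperbolic metric by Thurston's hyperbolization theorem \cite{Kap}, so the tameness theorem \cite{Agol1,CG} applies to the cover. We also recall that, by duality, the genera of the boundary components of a compact orientable $3$-manifold $Q$ add up to at most $b_1(Q)$.

The next result is used only to pass from convex cocompact groups to general ones.

\begin{theorem}\label{thm:approx}
A nonelementary Kleinian group generated by $r$ elements is a geometric limit of convex cocompact Kleinian groups generated by $r$ elements.
\end{theorem}

This combines two known facts. By the density theorem in its strong form, the group is a strong limit of geometrically finite groups without rank one cusps \cite{NS,Oh,BrS}. The rank two cusps are then removed by hyperbolic Dehn filling \cite{Th,Com}, which replaces a group by its quotients.

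\subsection{Sets of finite perimeter}
The perimeter $\Per(E)$ is the total variation of the indicator function of $E$. We use the following standard facts, see \cite{Mag,BZ}.

\begin{enumerate}
\item[(P1)] Perimeter is lower semicontinuous under $L^1_{loc}$ convergence, and a sequence of sets of bounded perimeter has a subsequence converging in $L^1_{loc}$.
\item[(P2)] $\Per(E\cap F)+\Per(E\cup F)\leq\Per(E)+\Per(F)$.
\item[(P3)] The total variation of a function $u$ equals $\int\Per(\{u>s\})\,ds$. Hence a local isometry does not increase the perimeter of a relatively compact set, as one sees by applying this formula to the function counting preimages.
\item[(P4)] If $M_0$ is a closed metric neighborhood of $C(\Ga)$ and $E\subset M$ is bounded, then $\Per(E\cap M_0)\leq\Per(E)$, by convexity of $M_0$.
\item[(P5)] Let $f$ be a smooth function on a Riemannian $3$-manifold. If $E$ minimizes $\Per(E)-\int_Ef$ under all modifications in sufficiently small balls, then $E$ is a domain with smooth embedded boundary of mean curvature $f$ \cite{Mas,Mor}.
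\item[(P6)] Let $B\subset\HH^3$ be a ball of radius $R$ and let $E\subset B$. Then $\Per(E)\geq\vol(E)\Per(B)/\vol(B)$. If $\vol(E)=\vol(B)/2$, then the perimeter of $E$ in the open ball is at least $2\pi(\cosh R-1)$, the area of an equatorial disk (see also \cite{BCW}).
\end{enumerate}

Mean curvature is the sum of the principal curvatures, with the sign for which it is positive on the boundary of a round ball. A \emph{mean convex domain} is a compact $3$-dimensional submanifold whose boundary, possibly empty, is smooth and has nonnegative mean curvature.

\subsection{Upper curvature bounds}
We need three facts.

\begin{enumerate}
\item[(C1)] A hyperbolic $3$-manifold with smooth boundary is locally CAT$(-1)$ in its path metric if no boundary point has two negative principal curvatures. This is a case of the theorem of Alexander, Berg and Bishop \cite{ABB}. It applies to mean convex domains.
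\item[(C2)] A finite piecewise spherical complex which is locally CAT$(1)$ and has no closed geodesic shorter than $2\pi$ is CAT$(1)$. The hyperbolic cone over a CAT$(1)$ space is CAT$(-1)$ \cite[II.5.4 and II.3.14]{BH}.
\item[(C3)] A geodesic triangle in a CAT$(-1)$ space is spanned by a $1$-Lipschitz map of its filled comparison triangle in $\HH^2$ \cite{Resh}. This map has area less than $\pi$.
\end{enumerate}

\begin{lemma}\label{lem:straight}
Let $Y$ be a space whose components are complete, locally CAT$(-1)$ length spaces. Let $S\to Y$ be a map of a closed oriented surface, possibly disconnected, of total genus at most $r$, where $r\geq1$. Then for every $\eta>0$ the class $[S]\in H_2(Y;\mathbb R)$ is represented by a real Lipschitz cycle of area at most $4\pi(r-1)+\eta$.
\end{lemma}

\begin{proof}
A surface of genus $g$ has simplicial volume $\max\{4g-4,0\}$ \cite{Th}. So $[S]$ is represented by a singular cycle $\sum c_i\sigma_i$ with $\sum|c_i|\leq4(r-1)+\eta/\pi$. The universal covers of the components of $Y$ are CAT$(-1)$. Replace each edge by the geodesic homotopic to it relative to its endpoints, and span each resulting triangle using (C3). The new cycle is homologous to the old one because the universal covers are contractible. Its area is at most $\pi\sum|c_i|$.
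\end{proof}

\subsection*{Notations}
Throughout, $M=\HH^3/\Ga$ and $\pi:\HH^3\to M$ is the projection. A \emph{polytope} is the convex hull of a finite subset of $\HH^3$ which is not contained in a geodesic, so it has dimension two or three. We put $A=4\pi(r-1)$.

\section{Geometry inside a mean convex domain}\label{sec:geom}

\subsection{Polyhedra without peaks}
A \emph{polyhedron} $K$ in a hyperbolic $3$-manifold $N$ is a finite union of sets $j(P)\subset\Int N$, where $P$ is a polytope and $j$ is a local isometry defined near $P$. Near any point $z\in K$, the set $K$ is the geodesic cone over a subset $\Lk(z,K)$ of the unit tangent sphere, called the \emph{link}. The link is the union of the links of the polytopes at the finitely many points which map to $z$.

\begin{definition}
A polyhedron \emph{has no peaks} if no connected component of any of its links is contained in an open hemisphere.
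\end{definition}

The following lemma is a variant of the criterion for two-convex polyhedral sets in \cite{AKP}.

\begin{lemma}\label{lem:cat}
Let $N$ be a cover of a mean convex domain, and let $K\subset N$ be a polyhedron without peaks. Let $Y$ be the disjoint union of the completions of the components of $N\setminus K$ in their path metrics. Then $Y$ is locally CAT$(-1)$.
\end{lemma}

\begin{proof}
At points of $N\setminus K$ this follows from (C1). Near a point lying over $z\in K$, the space $Y$ is the hyperbolic cone over the path completion $L$ of a component of $S^2\setminus\Lk(z,K)$. The space $L$ is a compact spherical surface with piecewise geodesic boundary, so it is locally CAT$(1)$. By (C2), it suffices to exclude a closed geodesic $c\subset L$ of length less than $2\pi$.

The image of such a curve in $S^2$ lies in an open hemisphere $H$. Identify $H$ with the Euclidean plane by central projection. This preserves geodesic segments, and it preserves the property that an angle is at least $\pi$. Hence $c$ becomes a closed local geodesic in the Euclidean path completion $\overline D$ of a component $D$ of $H\setminus\Lk(z,K)$.

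Since $K$ has no peaks, every component of $H\cap\Lk(z,K)$ is unbounded in the plane. Therefore $D$ is simply connected. So $\overline D$ is a complete, simply connected flat surface with polygonal boundary. It is thus CAT$(0)$, and contains no closed local geodesic. This is a contradiction.
\end{proof}

\subsection{Enclosing a polyhedron}

\begin{proposition}\label{prop:enclose}
Let $U\subset M$ be a connected mean convex domain, and let $q:N\to U$ be a connected cover such that $\pi_1(N)$ is generated by $r$ elements. Let $K\subset N$ be a polyhedron without peaks. Then
\[
\inf\{\Per(E): q(\Int K)\subset E\subset U\}\leq A.
\]
\end{proposition}

\begin{proof}
If $\partial U$ is empty, take $E=U$. Assume from now on that it is not.

We first check the hypotheses of Theorem \ref{thm:tame}. By (C1), $U$ is compact and locally CAT$(-1)$, so $\pi_1(U)$ does not contain $\mathbb Z^2$. An embedded sphere in $\Int U$ bounds a ball in $M$, and this ball lifts to $\HH^3$. If the ball is not contained in $U$, then the closure of its part outside $U$ lifts to a compact domain in $\HH^3$. At a point of this domain farthest from a fixed origin, both principal curvatures of $\partial U$ are negative. This contradicts mean convexity, so $U$ is irreducible.

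By Theorem \ref{thm:tame}, $\Int N$ is the interior of a compact manifold. Removing a thin collar gives a compact submanifold $Q\subset\Int N$ with $K\subset\Int Q$ and $b_1(Q)\leq r$. Thus $\partial Q$ has total genus at most $r$, and it lies in $N\setminus K$.

Let $Y$ be the space of Lemma \ref{lem:cat}. The natural map $\iota:Y\to N$ does not increase lengths, and its image misses $\Int K$. By Lemma \ref{lem:straight}, a fundamental cycle $z$ of $\partial Q$ satisfies $z'-z=\partial b$, where $b$ is a real $3$-chain in $Y$ and $z'$ is a Lipschitz cycle of area at most $A+\eta$. Hence $\iota_*z'$ is the boundary of the finite chain $[Q]+\iota_*b$ in $N$.

Enlarge $U$ by an open collar in $M$, and let $N^+\supset N$ be the corresponding cover. For $x\in N^+$ outside the support of $\iota_*z'$, which is a null set, let $u(x)$ be the local degree of $[Q]+\iota_*b$ at $x$. Then $u$ has compact support in $N$, and $u=1$ on $\Int K$. Since $H_3(N^+;\mathbb R)=0$, the function $u$ is also the multiplicity of any Lipschitz $3$-chain bounded by $\iota_*z'$. So its total variation in $N^+$ is at most $A+\eta$.

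By (P3), there is $s\in(0,1)$ such that $\{u>s\}$ has perimeter at most $A+\eta$, and its projection $E$ to $M$ satisfies the same bound. We have $q(\Int K)\subset E\subset U$, and $\eta>0$ is arbitrary.
\end{proof}

\subsection{Growing a polyhedron from the generators}\label{sub:grow}
Let $\ga_1,\dots,\ga_r$ be nontrivial elements of $\Ga$. Assume that the limit set of $\Ga'=\langle\ga_1,\dots,\ga_r\rangle$ is not contained in a round circle. Then $\Ga'$ preserves no point at infinity, no geodesic and no plane.

The smooth convex function $\sum_i d(x,\ga_ix)$ is proper on $\HH^3$. Otherwise it would be bounded along a ray, and $\Ga'$ would fix the endpoint of that ray. Let $p$ be a minimum point. By the first variation formula, the $2r$ unit vectors at $p$ pointing to the points $\ga_i^{\pm1}p$ add up to zero. These vectors do not all lie on one line. Indeed, $\ga_ip\neq\ga_i^{-1}p$ because $\Ga$ is torsion-free, so that line would be a common axis of the $\ga_i$.

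Let $F$ be the free group on $a_1,\dots,a_r$, acting on $\HH^3$ by $a_i\mapsto\ga_i$, and let $T$ be its Cayley tree. Let $\phi:T\to\HH^3$ be the equivariant map which sends a vertex $w$ to $wp$ and sends edges to geodesic segments at constant speed. We write $[y,y']$ for the arc between two points of $T$.

Fix $0<\rho<1$ smaller than all the distances $d(p,\ga_ip)$. Let $B$ be the convex hull of the $2r$ points at distance $\rho$ from $p$ on the segments from $p$ to $\ga_i^{\pm1}p$. Define $B'$ in the same way with $\rho/2$ in place of $\rho$, and put
\[
D_i=\Hull(B'\cup\ga_iB').
\]
In the Klein model centered at $p$, the origin is the barycenter of the $2r$ points defining $B$. This gives two properties.
\begin{enumerate}
\item[(a)] $p$ lies in the relative interior of $B'$, and $B'$ lies in the relative interior of $B$.
\item[(b)] The open segment from $p$ to $\ga_ip$ lies in the relative interior of $D_i$.
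\end{enumerate}
Some $D_i$ has dimension three, since otherwise $B$ would span a plane preserved by every $\ga_i$. We may assume that it is $D_1$. For $t\geq0$, let $T_t\subset T$ be the closed $t$-neighborhood of the edge $[1,a_1]$, and define
\[
C_t=\Hull(D_1\cup\phi(T_t)),\qquad Z_t=\pi(B\cup D_1\cup\dots\cup D_r\cup C_t).
\]
The $C_t$ are three-dimensional polytopes which increase continuously in the Hausdorff metric, and $C_0=D_1$. Their union is convex and contains $\Ga'p$, so it contains the interior of $\Hull(\Lambda(\Ga'))$.

\begin{theorem}\label{thm:reset}
If $U\subset M$ is a mean convex domain with $Z_t\subset\Int U$, then
\[
\inf\{\Per(E):\pi(C_t)\subset E\subset U\}\leq A.
\]
\end{theorem}

\begin{proof}
Since $Z_t$ is connected, we may assume that $U$ is connected. The map $\pi\circ\phi$ descends to a map of the rose $T/F$ into $U$. Let $q:N\to U$ be the based cover corresponding to the image of $\pi_1(T/F)$ in $\pi_1(U)$. Then $\pi_1(N)$ is generated by $r$ elements, and $\pi\circ\phi$ lifts to an $F$-invariant map $\psi:T\to N$.

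Each polytope $P\in\{B,D_1,\dots,D_r,C_t\}$ contains $p$. On a small convex neighborhood of $P$, the map $\pi$ has a unique lift $j_P$ to $N$ with $j_P(p)=\psi(1)$. Let $K=\bigcup_Pj_P(P)$. By Proposition \ref{prop:enclose}, it suffices to show that $K$ has no peaks.

Let $P,P'$ be two of these polytopes and let $w\in F$. Say that $wP'$ is \emph{attached} to $P$ if there is $y\in T$ with
\[
\phi([1,y])\subset P\quad\text{and}\quad\phi([w,y])\subset wP'.
\]
In that case path lifting shows that $j_P$ and $j_{P'}\circ w^{-1}$ both send $\phi(y)$ to $\psi(y)$. Both maps are lifts of $\pi$, so they agree near the convex set $P\cap wP'$.

We claim that every vertex $x$ of $P$ lies in the relative interior of some $wP'$ which is attached to $P$ and shares with $P$ a nondegenerate segment starting at $x$. There are three cases.
\begin{enumerate}
\item $P=B$. Then $x$ lies on the open segment from $p$ to $\ga_ip$ or to $\ga_i^{-1}p$. By (b) we can take $wP'=D_i$ or $a_i^{-1}D_i$, with $y=1$. The segment from $x$ to $p$ is shared.
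\item $P=D_i$. Then $x$ lies in $B'$ or in $\ga_iB'$. By (a) we can take $P'=B$ and $w=y=1$ or $w=y=a_i$. The polytope $wB'$ is shared.
\item $P=C_t$. If $x$ is a vertex of $D_1$, the choice in (2) works. Otherwise $x=\phi(y)$ for some $y\in T_t$, and $\phi([1,y])\subset C_t$. If $y$ is a vertex $w$ of $T$, take $wB$. If $y$ is interior to an edge $[w,wa_i]$, take $wD_i$. The image of a short arc of $T_t$ starting at $y$ is shared.
\end{enumerate}

Now let $z\in K$. The set $\Lk(z,K)$ is the union of the images of the links $\Lk(x,P)$ with $j_P(x)=z$. Each of these is connected, because $\dim P\geq2$. If $x$ is not a vertex of $P$, then $\Lk(x,P)$ contains two antipodal points. If $x$ is a vertex, then by the claim the image of $\Lk(x,P)$ meets the image of $\Lk(w^{-1}x,P')$, which contains two antipodal points. So every component of $\Lk(z,K)$ contains two antipodal points, and $K$ has no peaks.
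\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{theorem}\label{thm:compact}
Let $\Ga$ be convex cocompact, and let $\Ga'<\Ga$ be generated by $r\geq1$ elements. Then there is an increasing family $(E_s)_{s\in[0,1]}$ of bounded subsets of $M$ such that $\vol(E_s)=s\vol(E_1)$, $E_1\supset\pi(\Hull(\Lambda(\Ga')))$, and $\Per(E_s)\leq A$ for all $s$.
\end{theorem}

If $\Lambda(\Ga')$ lies in a circle, then its hull is a null set and we take $E_s=\emptyset$. Otherwise we discard trivial generators and use the construction of Section \ref{sub:grow}. In this case $r\geq2$. Fix a closed metric neighborhood $M_0$ of $C(\Ga)$ of radius $d(\pi(p),C(\Ga))+3$. It is compact, and by convexity its interior contains every $Z_t$, for every choice of $\rho$.

Fix $0<\eps<1$. We call a set $E\subset M_0$ \emph{reachable} if there is a chain
\[
\emptyset=F_0\subset F_1\subset\dots\subset F_n=E
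\]
with $\Per(F_i)\leq A+\eps$ and $\vol(F_{i+1}\setminus F_i)\leq\eps$ for all $i$. By deleting terms we can arrange that $\vol(F_{i+2}\setminus F_i)>\eps$, which bounds $n$. Hence, by (P1), the reachable sets form a compact subset of $L^1$.

\begin{lemma}\label{lem:shrink}
Let $E$ be reachable and let $E'\subset E$. If $\Per(E')\leq\Per(G)$ whenever $E'\subset G\subset E$, then $E'$ is reachable.
\end{lemma}

\begin{proof}
Intersect a chain for $E$ with $E'$. The volume increments do not increase, and (P2) gives
\[
\Per(F_i\cap E')\leq\Per(F_i)+\Per(E')-\Per(F_i\cup E')\leq\Per(F_i).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:barrier}
If a reachable set $E$ contains a neighborhood of a compact set $Z$, then there is a reachable mean convex domain $U$ with $Z\subset\Int U$.
\end{lemma}

\begin{proof}
Choose $\sigma>0$ so that the balls of radius $2\sigma$ centered in $Z$ are embedded and contained in $E$. Let $\kappa$ be the ratio of perimeter to volume for a ball of radius $\sigma$. Choose a smooth function $f\geq0$ which exceeds $\kappa$ on the $\sigma$-neighborhood of $Z$ and vanishes outside its $2\sigma$-neighborhood. The functional
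\[
J(G)=\Per(G)+\int_{M\setminus G}f
\]
is lower semicontinuous and satisfies the inequality in (P2).

Let $U_0$ minimize $J$ among subsets of $E$. Then $J(U_0)\leq J(E)=\Per(E)\leq A+\eps$. Since $f\geq0$, Lemma \ref{lem:shrink} shows that $U_0$ is reachable. Let $V$ be a ball of radius $\sigma$ centered in $Z$. From $J(U_0\cup V)\geq J(U_0)$ we get $J(U_0\cap V)\leq J(V)$. Together with (P6), this gives
\[
\int_{V\setminus U_0}f\leq\Per(V)-\Per(U_0\cap V)\leq\kappa\vol(V\setminus U_0).
\]
As $f>\kappa$ on $V$, we conclude that $V\subset U_0$. So $U_0$ contains a neighborhood of $Z$.

Suppose that $U_k$ has been defined and minimizes $J$ among its own subsets. Let $U_{k+1}$ minimize $J$ among the sets $G\subset M_0$ with $\vol(G\setminus U_k)\leq\eps$. Since
\[
J(G\cup U_k)\leq J(G)+J(U_k)-J(G\cap U_k)\leq J(G),
\]
we can choose $U_{k+1}\supset U_k$. The set $U_{k+1}$ again minimizes $J$ among its own subsets. It is reachable, because $\Per(U_{k+1})\leq J(U_{k+1})\leq J(U_0)$.

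Since $M_0$ has finite volume, we have $\vol(U_{k+1}\setminus U_k)<\eps$ for some $k$. Then $U=U_{k+1}$ minimizes $J$ under all modifications in sufficiently small balls. By (P4), this includes modifications which leave $M_0$. By (P5), $U$ has smooth boundary of mean curvature $f\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Let $O$ be the projection of the union of the open $2\rho$-neighborhoods of the $r$ segments from $p$ to $\ga_ip$. It contains $\pi(B\cup D_1\cup\dots\cup D_r)$. Choose $\rho$ so small that $\vol(O)$ and $\Per(O)$ are less than $\eps/2$. Define
\[
I=\{t\geq0:\text{some reachable set }E\supset\pi(C_t)\text{ has }\Per(E)\leq A\}.
\]
Taking $E=O$ shows that $0\in I$. The set $I$ is an interval. It is closed by (P1), the compactness of the class of reachable sets, and the continuity of $C_t$. We show that it has no largest element.

Let $t\in I$, let $E$ be as in the definition, and put $L=\pi(C_t)$. This is a compact polyhedron which is the closure of its interior. So its open $\eta$-neighborhoods $L^\eta$ satisfy
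\[
\vol(L^\eta\setminus L)=\eta\Per(L)+O(\eta^2).
\]
By the coarea formula, $\Per(L^\eta)\leq\Per(L)+o(1)$ along some sequence $\eta\to0$. The sets $E\cap L^\eta$ converge to $L$. So (P1) and (P2) give, along this sequence,
\[
\Per(E\cup L^\eta)\leq\Per(E)+\Per(L^\eta)-\Per(E\cap L^\eta)\leq A+o(1).
\]
Hence, for a suitable small $\eta$, the set $E\cup L^\eta\cup O$ is reached from $E$ in one further step. It contains a neighborhood of $Z_t$.

By Lemma \ref{lem:barrier}, there is a reachable mean convex domain $U$ with $Z_t\subset\Int U$. By continuity, $Z_{t'}\subset\Int U$ for some $t'>t$. Let $E'$ minimize perimeter among the sets between $\pi(C_{t'})$ and $U$. Then $\Per(E')\leq A$ by Theorem \ref{thm:reset}, and $E'$ is reachable by Lemma \ref{lem:shrink}. Thus $t'\in I$.

We conclude that $I=[0,\infty)$. Letting $t\to\infty$, we obtain a reachable set $E^\eps$ which contains $\pi(\Hull(\Lambda(\Ga')))$. For $s\in[0,1]$, let $E^\eps_s$ be the last term of a chain for $E^\eps$ whose volume is at most $s\vol(E^\eps)$. By (P1) and a diagonal argument, there is a sequence $\eps\to0$ along which $E^\eps_s$ converges for every rational $s$. The limits $E_s$ are nested, have perimeter at most $A$, and have volume $s\vol(E_1)$. Taking increasing unions defines $E_s$ for the remaining $s$, with the same properties.
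\end{proof}

We can now deduce the statements of the introduction.

\medskip
\noindent{\bf Proof of Theorem \ref{thm:main}:}
For convex cocompact groups this is Theorem \ref{thm:compact} with $\Ga'=\Ga$. In general we may assume that $C(\Ga)$ has nonempty interior. Let $\Ga_n\to\Ga$ be given by Theorem \ref{thm:approx}. There are relatively compact open sets $\Omega_n$ exhausting $M$ and embeddings $\Omega_n\to\HH^3/\Ga_n$ whose bi-Lipschitz constants tend to $1$ and whose lifts converge to the identity of $\HH^3$.

Pull back the families for $\Ga_n$ to families $E^n_s\subset\Omega_n$. Their perimeters in $\Omega_n$ are at most $A+o(1)$. Fix a finite measure $\mu$ on $M$ with positive continuous density, and reparametrize so that $\mu(E^n_s)=s\mu(E^n_1)$. The diagonal argument above gives an increasing family $E_s$ with $\mu(E_s)=s\mu(E_1)$ and $\Per(E_s)\leq A$. In particular, it is continuous in $L^1_{loc}$.

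A compact subset of the interior of $\Hull(\Lambda(\Ga))$ lies in the interior of the hull of finitely many loxodromic fixed points of $\Ga$. These are limits of loxodromic fixed points of $\Ga_n$, so the subset lies in $\Hull(\Lambda(\Ga_n))$ for large $n$. Therefore $E_1\supset C(\Ga)$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor:ball}:}
By continuity, some $E_s$ contains exactly half of the volume of the ball. Then (P6) gives $2\pi(\cosh R-1)\leq4\pi(r-1)$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor:gap}:}
Here $C(\Ga)=M$, so some $E_s$ has volume $\vol(M)/2$. This gives the first inequality. For closed $M$, Buser's inequality \cite{Bus} states that $\lambda_1\leq4h+10h^2$, so $\min\{\lambda_1,1\}\leq14h$. Congruence arithmetic manifolds satisfy $\lambda_1\geq3/4$ \cite{BuS}, and $448\pi/3<470$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:cc}:}
Let $\Ga'$ be generated by $r$ elements, where $8\pi(r-1)<h(M)\vol(M)$. If $\Lambda(\Ga')=S^2$, then Theorem \ref{thm:compact} gives a set of volume $\vol(M)/2$ and perimeter at most $4\pi(r-1)$, which is impossible. So $\Ga'$ has infinite index and is not a virtual fiber subgroup. By tameness and the covering theorem \cite{Can2}, every finitely generated subgroup of $\Ga$ other than a virtual fiber subgroup is convex cocompact. \qed

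\medskip
\noindent{\bf Proof of Corollary \ref{cor:cost}:}
We first find an expanding chain, following the approach of \cite{LLR}. By rigidity, we may assume that $\Ga<\mathrm{PGL}_2(k)$ for a number field $k$. Restriction of scalars embeds $\Ga$ in some $\mathrm{GL}_d(\mathbb Q)$. Over $\mathbb C$, its Zariski closure lies in a product of copies of $\mathrm{PGL}_2$ and maps onto each factor. So the identity component of the closure is semisimple, and in particular perfect. Under this hypothesis, the Cayley graphs of the reductions of $\Ga$ modulo square-free integers with large prime factors are expanders \cite{SGV}.

Take as moduli the products of the first $n$ sufficiently large primes. The kernels form a normal chain $\Ga_n$ with trivial intersection, and expansion gives $h(\HH^3/\Ga_n)\geq c>0$ \cite{Bro}. By Corollary \ref{cor:gap},
\[
\frac{\rank(\Ga_n)-1}{[\Ga:\Ga_n]}\geq\frac{c\vol(M)}{8\pi}>0.
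\]

On the other hand, a finite cover of $M$ fibers over the circle \cite{Agol2}. Its cyclic covers give subgroups $\Delta_n<\Ga$ of bounded rank whose indices tend to infinity. By residual finiteness, there is a normal chain $\Ga_n'<\Delta_n$ of finite index subgroups with trivial intersection. By Schreier's inequality, the ratio $(\rank-1)/\text{index}$ does not increase on passing to a finite index subgroup. So this chain has rank gradient zero.

Finally, the rank gradient of a normal chain with trivial intersection is one less than the cost of the associated free profinite action \cite[Theorem 1]{AN}. The two actions therefore have different costs. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor:genus}:}
All constants in this proof are universal. Fix a constant smaller than half the Margulis constant, and let $X$ be the complement in $M$ of those open Margulis tubes which have radius at least $2$. The injectivity radius is bounded below on $X$, and the boundary tori have bounded second fundamental forms and disjoint collars of definite width. So $X$ has a triangulation whose simplices are uniformly bi-Lipschitz to the standard simplex.

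For a vertex $v$, let $s(v)$ be the first time at which $E_s$ contains half of the volume of the star of $v$. Number the vertices $v_1,\dots,v_n$ so that $s(v_i)$ is nondecreasing. Fix $k$, and call an edge $v_iv_j$ \emph{cut} if $i\leq k<j$. For such an edge, $E_{s(v_k)}$ contains at least half of the star of $v_i$ and at most half of the star of $v_j$. By the relative isoperimetric inequality, it has a definite amount of perimeter in the union of the two stars. These unions have bounded overlap, so there are $O(r)$ cut edges.

Let $N_k$ be the union of the dual $3$-cells of $v_1,\dots,v_k$ and of the tubes all of whose boundary vertices are among $v_1,\dots,v_k$. The surface $\partial N_k$ consists of the $O(r)$ cells dual to the cut edges, together with proper subsurfaces of tori which have $O(r)$ boundary circles in total. Hence $\partial N_k$ has total genus $O(r)$. We obtain $N_{k+1}$ from $N_k$ by adding one cell of bounded complexity and at most one solid torus along its entire boundary. This amounts to attaching a bounded number of handles. Thus $M$ has a handle decomposition in which every level surface has total genus $O(r)$.

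The same bound then holds for a thin decomposition in the sense of Scharlemann and Thompson \cite{ST}, since thin position minimizes the largest complexity of a level first. They prove that every component of a thin level is an incompressible surface or an essential sphere. As $M$ is irreducible and non-Haken, there are no thin levels. So the decomposition is a Heegaard splitting of genus $O(r)$. \qed

\end{document}
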